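\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\re}{\operatorname{Re}}

\title[Bounded solutions with arbitrary initial positions]
{Bounded solutions to the three-body problem with arbitrary initial positions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$N$-body problem; bounded solutions; collisions; variational methods.}
\subjclass[2020]{70F07, 70F10, 70F16, 37J51.}

\begin{document}

\begin{abstract}
Given three positive masses and any collision-free configuration, we prove that Newton's equations have a solution starting from that configuration whose mutual distances remain between two positive constants for all future time. Any small negative energy and any small nonzero angular momentum can be prescribed, and the solution converges exponentially to an elliptic Lagrange solution. The same holds for $N$ bodies in the plane under a nondegeneracy condition, which we verify, for every $N$, on a nonempty open set of masses. We combine action minimization with a blow-up at total collision.
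\end{abstract}

\maketitle

\section{Introduction and statement of the main result}

This paper concerns bounded solutions, with prescribed initial positions, of the planar $N$-body problem
\begin{equation}\label{eq-main}
\ddot q=\nabla U(q),\qquad U(q)=\sum_{j<l}\frac{m_jm_l}{|q_j-q_l|}.
\end{equation}
Here $q$ belongs to $E=\{q\in\CC^N:\sum m_jq_j=0\}$, and gradients and norms refer to the scalar product $\langle q,q'\rangle=\re\sum m_jq_j\overline{q'_j}$. The energy and the angular momentum are
\[
h=\tfrac12|\dot q|^2-U(q),\qquad J=\langle\dot q,iq\rangle .
\]

Chazy \cite{Cha} divided the motions of three bodies into seven classes according to their final behavior. Which of them can be produced from a given configuration by choosing the velocities? Maderna and Venturelli proved that every configuration is the starting point of a parabolic motion \cite{MV09}, and of hyperbolic motions with any collision-free limit shape \cite{MV20}. The mixed case was treated by Burgos \cite{Bur} and by Polimeni and Terracini \cite{PT}; see also \cite{CY} for the restricted problem. These theorems hold for any number of bodies. They all produce free-time minimizers on a half-line. Such curves have nonnegative energy and all their mutual distances diverge \cite{BM}, so this approach cannot give a bounded motion.

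Many bounded motions are known. They include homographic solutions, invariant tori in the planetary regime \cite{Arn}, symmetric periodic minimizers \cite{Che,FT}, and the chaotic sets near triple collision of \cite{Moe,MM}. In these constructions the initial configuration is not at our disposal. As far as we know, it was not known whether an arbitrary triangle, for instance with three comparable masses, is the starting point of any bounded motion at all.

We show that it is. Let $\mu$ be the minimum of $U$ on the unit sphere of $E$, and call \emph{minimal configuration} any point $s_0$ where it is attained. If $\zeta$ is a complex-valued solution of
\begin{equation}\label{eq-kepler}
\ddot\zeta=-\mu\,\zeta/|\zeta|^3,
\end{equation}
then $\zeta s_0$ solves \eqref{eq-main}. For $N=3$ the minimal configurations are the equilateral triangles, and these are the solutions of Lagrange.

\begin{theorem}\label{teo-three}
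Let $N=3$, let the masses be arbitrary positive numbers and let $s_0$ be a minimal configuration. There exists $\epsilon>0$ with the following property. For every collision-free $x\in E$ and all $h,J$ such that
\begin{equation}\label{eq-range}
0<-h|x|<\epsilon,\qquad 0<J^2<\epsilon|x|,
\end{equation}
equation \eqref{eq-main} has a collision-free solution $q:[0,+\infty)\to E$ with $q(0)=x$, energy $h$ and angular momentum $J$, such that
\begin{equation}\label{eq-conv}
|q(t)-\zeta(t)s_0|+|\dot q(t)-\dot\zeta(t)s_0|\le Ce^{-t/C},\qquad t\ge0,
\end{equation}
for some $C>0$ and some elliptic solution $\zeta$ of \eqref{eq-kepler}. In particular, all the mutual distances are bounded and bounded away from zero.
\end{theorem}

Since three points are always coplanar, this also answers the question for three bodies in space.

To state the result for more bodies, let $F$ be the orthogonal complement of $\CC s_0$ in $E$, and let $D\geq0$ be the real-linear symmetric operator on $F$ defined by
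\[
\langle Du,u\rangle=|u|^2+\mu^{-1}d^2U(s_0)(u,u).
\]

\begin{definition}\label{def-reg}
A minimal configuration $s_0$ is \emph{regular} if $D$ is positive definite and the equation
\begin{equation}\label{eq-jacobi}
\frac{d^2u}{df^2}+2i\frac{du}{df}=\frac{Du}{1+\cos f}
\end{equation}
has no nontrivial solution in $H^1_0((-\pi,\pi);F)$.
\end{definition}

This is a form of the collision nondegeneracy condition of Hu and Ou \cite{HO}; see also \cite{HW}.

\begin{theorem}\label{teo-N}
The conclusion of Theorem \ref{teo-three} holds for every $N\ge3$ whenever $s_0$ is regular. For each $N$ there is a nonempty open set of masses for which all minimal configurations are regular.
\end{theorem}

For $N\ge4$ we do not know whether a regular minimal configuration exists for all masses. We also leave open the corresponding question for parabolic-elliptic and oscillatory motions.

Our approach has a parallel in the study of the forced Kepler problem by Boscaggin, Dambrosio and Papini \cite{BDP}. They minimize the action in a class which allows collisions, blow up each collision, and compare it with the direct and indirect Keplerian arcs. The only collisions which survive the comparison are reflections. In that borderline case the competing arc is a parabola making one full turn, and it ties with the collision path. A similar picture appears here at the \emph{total} collision. A minimizer can lead any configuration close to a homothetic motion which, continued by reflections, is bounded. A small angular momentum replaces every reflection by the parabola. Equation \eqref{eq-jacobi} is the Jacobi equation of this arc, and the second variation of the action along it shows that the replacement can be carried out infinitely many times.

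The orbit formed by a homothetic motion and the parabola is the one used by Moeckel \cite{Moe}. The hyperbolicity of very eccentric homographic solutions under a nondegeneracy condition is also known \cite{MSS,HO}. We give a proof because we need estimates which are uniform in the eccentricity. What is new is that the stable manifolds of these solutions reach every configuration.

In Section \ref{sec2} we minimize the action with a terminal cost and obtain a solution which starts at $x$ and arrives near $s_0$ with a prescribed relation between position and momentum. In Section \ref{sec3} we use the blow-up to choose the cost so that the solution remains bounded afterwards, and then we check regularity.

\section{Minimizing the action functional}\label{sec2}

Fix a minimal configuration $s_0$. A change of the unit of time multiplies $U$ by a constant and leaves $D$ unchanged. Until the end of Section \ref{sec32} we therefore assume $\mu=1$, so that $U(q)\ge1/|q|$.

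Near $\CC s_0\setminus\{0\}$ we use the coordinates
\[
q=re^{i\theta}s(u),\qquad s(u)=\sqrt{1-|u|^2}\,s_0+u,\qquad u\in F,\quad |u|<1.
\]
Then
\[
|\dot q|^2=\dot r^2+r^2\big(\dot\theta+\langle iu,\dot u\rangle\big)^2+r^2g_u(\dot u,\dot u),
\]
where $g_u=\langle\cdot,\cdot\rangle+O(|u|^2)$ is a smooth metric. The momentum conjugate to $\theta$ is $J$. If $p\in F$ is the momentum conjugate to $u$, the energy is
\begin{equation}\label{eq-ham}
h=\frac{\dot r^2}2+\frac{J^2}{2r^2}+\frac{K(u,p-Jiu)}{r^2}-\frac{V(u)}r,
\end{equation}
where
\[
K(u,w)=\tfrac12g_u^{-1}(w,w),\qquad V(u)=U(s(u))=1+\tfrac12\langle Du,u\rangle+O(|u|^3).
\]
Choose $\delta_0\in(0,1)$ such that $s(u)$ is collision-free and $K(u,w)\le|w|^2$ for $|u|\le\delta_0$. For $0<\delta\le\delta_0$ let
\[
\Sigma_\delta=\{e^{i\theta}s(u):\theta\in\RR,\ |u|\le\delta\}.
\]
Let $\mathcal S_\delta$ be the set of $\frac14$-Lipschitz functions $S$ on $\{|u|\le\delta\}$ with $S(0)=0$ and $S(u)\ge|u|^2/4$. It is compact for uniform convergence.

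The states with $q\in\Sigma_{\delta_0}$, nonpositive energy and $\dot r\le-1$ form a compact collision-free set. Hence there is $c\in(0,1)$ such that:
\begin{itemize}
\item[(C)] the solution through any such state, followed backward in time, reaches $r=1+c$ without entering $\{r<1\}$.
\end{itemize}

We use two known facts about the action $\int(\frac12|\dot q|^2+U)\,dt$.
\begin{itemize}
\item[(A1)] There is $C_0$ such that any two distinct points $x,x'\in E$, with or without collisions, are joined in some time by a path of action at most $C_0|x-x'|^{1/2}$ (Maderna \cite{Mad}).
\item[(A2)] A path of finite action which minimizes among uniformly close paths with the same endpoints and time interval has no collisions at interior times (Marchal's theorem \cite{Mar,Che,FT}).
\end{itemize}
In the ball $|q|\le2$ the Lagrangian is at least $\max\{|\dot q|,1/2\}$. Therefore, if $|x|\le1$ and $|x-x'|$ is small, the path in (A1) stays in this ball, and its length and duration are $O(|x-x'|^{1/2})$.

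Given $\delta$, define
\[
\mathcal X=\{\gamma\in H^1([0,1];E):\ |\gamma(t)|\le2\text{ for all }t,\ \gamma(1)\in\Sigma_\delta\},
\]
with the uniform distance. Denote by $u_\gamma$ the $u$-coordinate of $\gamma(1)$. For $-1/8\le h\le0$ set
\[
\mathcal A_h(\gamma)=\Big(2\int_0^1|\dot\gamma|^2\,dt\int_0^1(U(\gamma)+h)\,dt\Big)^{1/2}.
\]
For nonconstant $\gamma$, this is the minimum over $T>0$ of $\int_0^T(\frac12|\dot q|^2+U+h)\,dt$, where $q(t)=\gamma(t/T)$. For the optimal $T$ the mean energy of $q$ equals $h$. Since $U\ge1/2$ along the paths of $\mathcal X$, the functional $\mathcal A_h$ is lower semicontinuous, its sublevel sets are compact, and
\begin{equation}\label{eq-compare}
\sqrt{1+2h}\,\mathcal A_0\le\mathcal A_h\le\mathcal A_0 .
\end{equation}

We begin with the case of zero energy and zero angular momentum, which is close to the problem studied in \cite{MV09}.

\begin{proposition}\label{prop-zero}
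For every $\delta\in(0,\delta_0]$ there is $\eta\in(0,1)$ with the following property. Let $|x|=\eta$, collisions being allowed, and let $S\in\mathcal S_\delta$. The set $\mathcal M$ of minimizers of $\mathcal A_0(\gamma)+S(u_\gamma)$ on $\{\gamma\in\mathcal X:\gamma(0)=x\}$ is nonempty and compact. Every $\gamma\in\mathcal M$ is collision-free on $(0,1]$ and satisfies
\begin{equation}\label{eq-interior}
|u_\gamma|\le\delta/2,\qquad\max|\gamma|\le1+c/2 .
\end{equation}
\end{proposition}

\begin{proof}
Join $x$ to $\eta s_0$ by (A1), and then follow the radial solution of zero energy up to $s_0$. For small $\eta$ this gives an admissible path with value at most
\[
C_0\sqrt{2\eta}+2\sqrt2\,(1-\sqrt\eta).
\]
The direct method shows that $\mathcal M$ is nonempty and compact. For any admissible path, with $r=|\gamma|$, we have
\[
\mathcal A_0(\gamma)\ge\int_0^1\sqrt{2/r}\,|\dot r|\,dt\ge2\sqrt2\,\big(1-\sqrt\eta+2(\max\sqrt r-1)\big).
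\]
Hence every minimizer satisfies
\[
\tfrac14|u_\gamma|^2+4\sqrt2\,(\max\sqrt r-1)\le C_0\sqrt{2\eta},
\]
and \eqref{eq-interior} follows for small $\eta$. The constraint $|\gamma|\le2$ is then inactive, so (A2) excludes collisions on $(0,1)$. The endpoint $\gamma(1)\in\Sigma_\delta$ is collision-free.
\end{proof}

To prescribe the angular momentum we subtract $J\theta$ from the functional, where $\theta$ is the final angle. This term is multivalued, and the resulting functional has no absolute minimum. The absence of collisions provides a single-valued branch near $\mathcal M$, and this is enough.

\begin{theorem}\label{teo-min}
Let $\delta\in(0,\delta_0]$ and let $\eta$ be as in Proposition \ref{prop-zero}. There is $\epsilon_1>0$ such that the following holds. If $x$ is collision-free, $|x|=\eta$, $-\epsilon_1<h\le0$, $|J|<\epsilon_1$, and $S\in\mathcal S_\delta$ is of class $C^1$, then \eqref{eq-main} has a collision-free solution on some interval $[0,T]$, with $q(0)=x$, energy $h$ and angular momentum $J$, which at time $T$ satisfies
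\begin{equation}\label{eq-arrival}
r=1,\qquad\dot r>0,\qquad|u|<\delta,\qquad p=-\nabla S(u).
\end{equation}
\end{theorem}

\begin{proof}
Suppose that the conclusion fails for a sequence $(x_n,h_n,J_n,S_n)$ with $h_n,J_n\to0$. We may assume that $x_n\to x$ and that $S_n\to S\in\mathcal S_\delta$ uniformly. Let $\mathcal M$ be the set of minimizers associated with $(x,S)$, and let $\mathfrak m$ be the minimum value.

Since $x\neq0$, there are two bodies for which $b(q)=q_j-q_l$ does not vanish at $x$. By Proposition \ref{prop-zero}, $|b(\gamma(t))|$ has a positive lower bound for $\gamma\in\mathcal M$ and $t\in[0,1]$. Let $\mathcal N$ be the closed $\varrho$-neighborhood of $\mathcal M$ in $\mathcal X$. We take $\varrho$ so small that every $\gamma\in\mathcal N$ satisfies $|u_\gamma|<\delta$, $\max|\gamma|<1+c$, and
\[
|b(\gamma)-b(\gamma_*)|\le\tfrac12|b(\gamma_*)|\quad\text{on }[0,1]
\]
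for some $\gamma_*\in\mathcal M$. Fix a branch of $\arg b$ on the set $|b-b(x)|\le\frac12|b(x)|$ and continue it along each $\gamma\in\mathcal N$. Fix also a continuous branch of $\arg b(s(u))$ for $|u|\le\delta$. Then
\[
\theta_\gamma=\arg b(\gamma(1))-\arg b(s(u_\gamma))
\]
is continuous and bounded on $\mathcal N$, and $\gamma(1)=e^{i\theta_\gamma}s(u_\gamma)$. Consider
\[
\mathcal B_n(\gamma)=\mathcal A_{h_n}(\gamma)+S_n(u_\gamma)-J_n\theta_\gamma
\qquad\text{on }\ \mathcal N_n=\{\gamma\in\mathcal N:\gamma(0)=x_n\}.
\]

Join $x_n$ to $x$ by (A1), continue with a fixed element of $\mathcal M$ run in its optimal time, and rescale the time interval to $[0,1]$. These paths converge uniformly to that element of $\mathcal M$. Hence $\mathcal N_n$ is nonempty for large $n$, and $\mathcal B_n$ has a minimizer $\gamma_n$ on it, with $\limsup\mathcal B_n(\gamma_n)\le\mathfrak m$. By \eqref{eq-compare} and lower semicontinuity, the sequence $\gamma_n$ is relatively compact and all its limit points belong to $\mathcal M$. So, for large $n$, the path $\gamma_n$ lies in the interior of $\mathcal N$.

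Let $q(t)=\gamma_n(t/T)$, where $T$ is the optimal time. Small variations with fixed endpoints do not change $u_\gamma$ or $\theta_\gamma$. Thus (A2) applies. Both endpoints being collision-free, $q$ is a classical solution on $[0,T]$, and its energy is $h_n$. Varying the endpoint in $\Sigma_\delta$ shows that its angular momentum is $J_n$ and that $p=-\nabla S_n(u)$ at time $T$.

It remains to find the sign of $\dot r(T)$. For large $n$ we have $|J_n|\le1/4$ and $|p-J_niu|\le1/2$ at time $T$. Then \eqref{eq-ham} gives
\[
\dot r(T)^2\ge2\big(1-\tfrac14-\tfrac18\big)-\tfrac1{16}>1.
\]
If $\dot r(T)$ were negative, (C) and $|x_n|<1$ would give $\max|\gamma_n|\ge1+c$, which is false. Hence \eqref{eq-arrival} holds, a contradiction.
\end{proof}

\section{Exploring the total collision}\label{sec3}

In Sections \ref{sec31} and \ref{sec32} we assume that $s_0$ is regular, and we construct a cost $S$ for which \eqref{eq-arrival} implies \eqref{eq-conv}. Regularity is then verified in Sections \ref{sec33} and \ref{sec34}.

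\subsection{The blow-up and the reflected motion}\label{sec31}

Let $h<0$ and $J\ne0$ be small. Following McGehee \cite{McG}, set
\[
\nu=\sqrt r\,\dot r,\qquad\omega=\frac J{\sqrt r},\qquad k=-hr,\qquad w=\frac{p-Jiu}{\sqrt r},\qquad dt=r^{3/2}d\tau,
\]
and denote $d/d\tau$ by a prime. With $\rho=\log r$ and
\[
W(\rho,\nu)=\tfrac12\nu^2+\tfrac12\omega^2+k=\tfrac12\nu^2+\tfrac12J^2e^{-\rho}-he^\rho,
\]
the energy relation \eqref{eq-ham} reads $W=V(u)-K(u,w)$. On this level, Hamilton's equations become
\begin{equation}\label{eq-blow}
\begin{aligned}
\rho'&=W_\nu,&\qquad\nu'&=-W_\rho+K,\\
u'&=K_w,&w'&=-\tfrac12\nu w-2i\omega K_w-K_u+\nabla V .
\end{aligned}
\end{equation}

For $u=w=0$ we obtain an elliptic solution of \eqref{eq-kepler}, which runs periodically along the closed curve $W=1$. Let $(\rho_0,\nu_0)$ be this solution, normalized by
\[
\rho_0(0)=0,\qquad\nu_0(0)=\sqrt{2+2h-J^2}>1.
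\]
Let $P$ be its period in $\tau$, and let $\omega_0,k_0$ be the corresponding values of $\omega,k$. Along it,
\begin{equation}\label{eq-base}
\nu'=\tfrac12\omega^2-k,\qquad\omega'=-\tfrac12\nu\omega,\qquad k'=\nu k,\qquad\tfrac12\nu^2+\tfrac12\omega^2+k=1,
\end{equation}
and $k\omega^2=-hJ^2$. The linearized equation for the shape is
\begin{equation}\label{eq-lin}
u''+\tfrac12\nu u'+2i\omega u'=Du.
\end{equation}

As $hJ^2\to0$, the limiting solutions of \eqref{eq-base} satisfy $k\omega^2=0$. Those with $\omega\equiv0$ are homothetic motions. The others describe the parabola, which joins a total collision to the ejection along the same ray.

\begin{lemma}\label{lem-limit}
Let $(\nu,\omega,k)$ solve \eqref{eq-base} on $\RR$, with $k\ge0$ and $k\omega^2=0$. If $u$ solves \eqref{eq-lin} and $(u,u')$ is bounded on $\RR$, then $u=0$.
\end{lemma}

\begin{proof}
Let $d>0$ be the least eigenvalue of $D$. Suppose first that $\omega\equiv0$. Then $\phi=|u|^2$ satisfies $\phi''+\frac12\nu\phi'\ge2d\phi$. Take $\alpha>0$ with $\alpha^2+\alpha<2d$. Since $|\nu|\le\sqrt2$, the function $\phi-\lambda\cosh(\alpha\tau)$ cannot have a positive maximum, for any $\lambda>0$. It tends to $-\infty$ at both ends, so it is nonpositive. Letting $\lambda\to0$ gives $u=0$.

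Otherwise $k\equiv0$ and, after a time shift,
\[
\nu=\sqrt2\tanh(\tau/\sqrt2),\qquad\omega=\pm\sqrt2/\cosh(\tau/\sqrt2).
\]
The true anomaly $f=\int_0^\tau\omega$ ranges over $(-\pi,\pi)$, and $\omega^2=1+\cos f$. In this variable \eqref{eq-lin} becomes \eqref{eq-jacobi}.

As $\tau\to\pm\infty$, the coefficients of \eqref{eq-lin} converge to those of a hyperbolic autonomous equation. The decay rates of the limit equation are the eigenvalues of
\begin{equation}\label{eq-B}
B=\tfrac{\sqrt2}4I+\big(\tfrac18I+D\big)^{1/2}>\tfrac1{\sqrt2}I .
\end{equation}
By the roughness of exponential dichotomies \cite{Cop}, a bounded solution satisfies $|u|+|u'|=O(e^{-\alpha|\tau|})$ for some $\alpha>1/\sqrt2$. Thus $u$ and $du/df=u'/\omega$ tend to zero as $f\to\pm\pi$. So $u\in H^1_0$, and $u=0$ by Definition \ref{def-reg}.
\end{proof}

Write \eqref{eq-lin}, with the coefficients $\nu_0,\omega_0$, as $y'=Ay$, where $y=(u,w)$ and $w=u'$. Let $C_b$ and $C^1_b$ be the spaces of bounded continuous functions on $[0,+\infty)$ with values in $F\times F$, the second also with bounded continuous derivative.

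\begin{lemma}\label{lem-linear}
There is $C_1$ such that, for all sufficiently small $h<0$ and $J\neq0$, the map
\[
\mathcal T:C^1_b\to C_b\times F,\qquad\mathcal Ty=(y'-Ay,\,u(0)),
\]
is bijective, and
\begin{equation}\label{eq-bound}
\|y\|_\infty\le C_1\big(\|y'-Ay\|_\infty+|u(0)|\big).
\end{equation}
Moreover, the value $w(0)$ of $\mathcal T^{-1}(0,a)$ tends to $-Ba$ as $(h,J)\to(0,0)$.
\end{lemma}

\begin{proof}
As $(h,J)\to(0,0)$, the functions $(\nu_0,\omega_0,k_0)$ converge locally uniformly to the equilibrium $(\sqrt2,0,0)$. For these constant coefficients, the solutions of \eqref{eq-lin} which are bounded on $[0,+\infty)$ are exactly $u=e^{-\tau B}u(0)$.

If \eqref{eq-bound} fails, there are $(h_n,J_n)\to(0,0)$ and $y_n$ with $\|y_n\|_\infty=1$ and $\mathcal T_ny_n\to0$. Choose $\tau_n$ with $|y_n(\tau_n)|\ge1/2$. If $\tau_n$ has a bounded subsequence, the Ascoli--Arzel\`a theorem gives a nontrivial bounded solution of the autonomous equation with $u(0)=0$, which is impossible. If $\tau_n\to+\infty$, translate $y_n$ and the coefficients by $\tau_n$. A subsequence converges to a nontrivial solution on $\RR$ which contradicts Lemma \ref{lem-limit}. This proves \eqref{eq-bound}.

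The same translation argument shows that, for small $h$ and $J$, the periodic system $y'=Ay$ has no nontrivial solution bounded on $\RR$. So it has no Floquet multiplier of modulus one. It is Hamiltonian in the variables $(u,p)$, which are related to $(u,w)$ by a periodic linear change. Hence its stable subspace has the same dimension as $F$. By \eqref{eq-bound}, the map $y\mapsto u(0)$ is injective on that subspace, and therefore onto $F$. A hyperbolic periodic system has a bounded solution for every bounded forcing term, so $\mathcal T$ is surjective.

Finally, the functions $\mathcal T^{-1}(0,a)$ are uniformly bounded. Every locally uniform limit of them is the solution $u=e^{-\tau B}a$, which gives the last assertion.
\end{proof}

\subsection{The terminal cost}\label{sec32}

We now pass to the nonlinear equations. The period $P$ diverges as $(h,J)\to(0,0)$, so the point is to obtain a stable manifold whose size does not shrink.

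\begin{proposition}\label{prop-cost}
There are $\delta\in(0,\delta_0]$ and $\epsilon_2>0$ with the following property. If $0<-h<\epsilon_2$ and $0<|J|<\epsilon_2$, there is $S\in\mathcal S_\delta$ of class $C^1$ such that every solution with energy $h$ and angular momentum $J$ which satisfies \eqref{eq-arrival} at some time exists for all later times, has no collisions, and converges exponentially, together with its velocity, to an elliptic solution $\zeta s_0$.
\end{proposition}

\begin{proof}
In Steps 1--3 all the constants are independent of $h$ and $J$.

\emph{Step 1: elimination of the radial variables.} The derivatives of $W$ of each order are uniformly bounded on $\{W\le2\}$. Take a smooth $\chi:\RR\to[0,1]$ with $\chi(\nu)=1$ for $|\nu|\le1/2$ and $\chi(\nu)=0$ for $|\nu|\ge1$. On the curve $W=1$ we have
\[
W_\rho^2=(1-\nu^2/2)^2+2hJ^2,
\]
so $\chi W_\rho^2+\nu^2\ge1/4$ for small $h,J$. Define the vector
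\[
n(\sigma)=\frac{(\chi W_\rho,\ \nu)}{\chi W_\rho^2+\nu^2},\quad\text{evaluated at }(\rho_0(\sigma),\nu_0(\sigma)),
\]
and write
\[
(\rho,\nu)=(\rho_0(\sigma),\nu_0(\sigma))+\lambda n(\sigma).
\]
This map has uniformly bounded derivatives for $|\lambda|$ small. At $\lambda=0$ its Jacobian determinant is $dW(n)=1$. It is thus a local diffeomorphism on a strip of uniform width, and we pull back \eqref{eq-blow} to that strip.

Since $V-K=1+O(|y|^2)$, where $y=(u,w)$, the energy relation can be solved for $\lambda=\lambda(\sigma,y)=O(|y|^2)$. The first line of \eqref{eq-blow} then gives $\sigma'=1+O(|y|^2)$. Taking $\sigma$ as the independent variable, we obtain on a fixed ball around $y=0$ the $P$-periodic system
\begin{equation}\label{eq-red}
\frac{dy}{d\sigma}=A(\sigma)y+R(\sigma,y).
\end{equation}
Here $R$ and $\partial_yR$ vanish at $y=0$, and $\partial_y^2R$ is uniformly bounded. Since $\nu_0(0)>1$, the first component of $n(0)$ vanishes. Therefore $r=1$ and $\dot r>0$ whenever $\sigma$ is a multiple of $P$.

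\emph{Step 2: the stable solutions.} Let $\beta=1/(2C_1)$ and $\|y\|_\beta=\sup_{\sigma\ge0}e^{\beta\sigma}|y(\sigma)|$. Multiplying the unknown by $e^{\beta\sigma}$ replaces $A$ by $A+\beta I$. By Lemma \ref{lem-linear} and a Neumann series, $\mathcal T$ is invertible in the weighted spaces too, with the constant $2C_1$ in \eqref{eq-bound}. For $\delta$ small and $|a|\le\delta$, the map
\[
y\mapsto\mathcal T^{-1}\big(R(\cdot,y),a\big)
\]
is a contraction of the ball $\|y\|_\beta\le4C_1\delta$. Its fixed point $y_a=(u_a,w_a)$ solves \eqref{eq-red}, has $u_a(0)=a$, and is a $C^1$ function of $a$ in the weighted norm. Moreover,
\[
\|y_a\|_\beta\le4C_1|a|,\qquad y_a=\mathcal T^{-1}(0,a)+O(|a|^2).
\]
By \eqref{eq-B} and the last assertion of Lemma \ref{lem-linear}, we can fix $\delta$, and then $\epsilon_2$, so small that
\begin{equation}\label{eq-sign}
-\langle w_a(0),a\rangle\ge\tfrac12|a|^2,\qquad|w_a(0)+Jia|\le\tfrac14\qquad\text{for }|a|\le\delta.
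\end{equation}

\emph{Step 3: the generating function.} At $\sigma=0$ the momentum of $y_a$ is $p(a)=w_a(0)+Jia$. The passage from $\sigma=0$ to $\sigma=jP$ is a Poincar\'e map of the Hamiltonian \eqref{eq-ham} on the section $r=1$ of an energy level. It therefore preserves $dp\wedge du$. Since $\partial_ay_a(jP)\to0$ as $j\to\infty$, this form vanishes on the graph of $p(a)$. Hence $p(a)=-\nabla S(a)$, with
\[
S(a)=-\int_0^1\langle p(\xi a),a\rangle\,d\xi=-\int_0^1\langle w_{\xi a}(0),a\rangle\,d\xi .
\]
By \eqref{eq-sign}, $S\in\mathcal S_\delta$. The values of $h$ and $J$ and the conditions \eqref{eq-arrival} determine the state up to a rotation. So any solution satisfying them is given, from that time on, by one of the $y_a$.

\emph{Step 4: convergence.} Now fix $h$ and $J$. Along $y_a$ the size $r$ stays in a compact subset of $(0,+\infty)$, and $|u|\le\delta_0$ if $\delta$ was chosen small enough. Thus there are no collisions and $t\to+\infty$ at a rate comparable to $\sigma$. Since $\theta'=\omega-\langle iu,u'\rangle$, we have
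\[
\frac{dt}{d\sigma}=e^{3\rho_0(\sigma)/2}+O(e^{-2\beta\sigma}),\qquad\frac{d\theta}{d\sigma}=\omega_0(\sigma)+O(e^{-2\beta\sigma}).
\]
The differences between $t,\theta$ and their values on the elliptic reference solution therefore converge exponentially to constants. Shifting and rotating the reference solution by these constants gives the required $\zeta$.
\end{proof}

\begin{proof}[Proof of the first assertion of Theorem \ref{teo-N}]
Take $\delta,\epsilon_2$ from Proposition \ref{prop-cost} and then $\eta,\epsilon_1$ from Theorem \ref{teo-min}. The scaling $q(t)\mapsto\lambda q(\lambda^{-3/2}t)$ preserves solutions and the quantities $h|x|$ and $J^2/|x|$. So we may assume $|x|=\eta$. For $\epsilon$ small, \eqref{eq-range} then implies that $|h|$ and $|J|$ are less than $\epsilon_1$ and $\epsilon_2$. Apply Theorem \ref{teo-min} with the function $S$ of Proposition \ref{prop-cost}. The resulting solution starts at $x$ and satisfies \eqref{eq-conv}.
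\end{proof}

\subsection{The Keplerian arc and the case of three bodies}\label{sec33}

For a symmetric operator $D$ on a Hermitian space, consider on $H^1_0(-\pi,\pi)$ the form
\[
Q_D(u)=\int_{-\pi}^{\pi}\Big(|u_f|^2+2\langle iu,u_f\rangle+\frac{\langle Du,u\rangle}{1+\cos f}\Big)df .
\]
It is continuous by Hardy's inequality, and its Euler--Lagrange equation is \eqref{eq-jacobi}. Thus a minimal configuration is regular if both $D$ and $Q_D$ are positive definite.

On $\CC=\RR^2$, the matrix $D_K=\operatorname{diag}(3,0)$ gives the second variation of the Kepler action along the parabola. Its nonnegativity is the infinitesimal counterpart, for one full turn, of the action estimates for Keplerian arcs in \cite{Gor,BDP}.

\begin{lemma}\label{lem-arc}
On $\CC$, the forms $Q_{D_K}$ and $Q_I$ are nonnegative. If $D$ has eigenvalues $d_1\ge d_2>0$ with $d_1+2d_2>3$, then $Q_D$ is positive definite.
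\end{lemma}

\begin{proof}
Write $u=\phi+i\psi$. Integrating by parts and using $\int\psi_f=0$, we find
\[
Q_{D_K}(u)=\ell(\phi,\phi)+\int(\psi_f+2\phi)^2\ge\ell(\phi,\phi)+\frac2\pi\Big(\int\phi\Big)^2,
\]
where $\ell$ is the bilinear form of the operator
\[
L=-\frac{d^2}{df^2}-4+\frac3{1+\cos f}.
\]
The functions $X=\cos f\,(1+\cos f)$ and $Y=\sin f\,(1+\cos f)$ satisfy
\[
LX=-2,\qquad\int X=\pi,\qquad LY=0 .
\]
Since $Y$ has no zeros in $(-\pi,0)$ or $(0,\pi)$, Jacobi's criterion shows that $\ell\ge0$ on the hyperplane $\phi(0)=0$. So $\ell$ is not negative definite on any two-dimensional subspace.

Set $\tilde\phi=\phi-\frac1\pi(\int\phi)X$. Then $\ell(X,\tilde\phi)=-2\int\tilde\phi=0$ and $\ell(X,X)=-2\pi<0$. It follows that
\[
0\le\ell(\tilde\phi,\tilde\phi)=\ell(\phi,\phi)+\frac2\pi\Big(\int\phi\Big)^2,
\]
and hence $Q_{D_K}\ge0$.

With $v=e^{if}u$ we have
\[
Q_I(u)=\int\Big(|v_f|^2-|v|^2+\frac{|v|^2}{1+\cos f}\Big).
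\]
This is nonnegative, because $1+\cos f$ is a positive solution of its Euler--Lagrange equation.

For the last assertion, rotate the plane so that $D=\operatorname{diag}(d_1,d_2)$, and let $\lambda=\min\{d_2,1\}$. Then
\[
D\ge\lambda I+(1-\lambda)D_K+\operatorname{diag}(d_1+2\lambda-3,\,0),
\]
and $d_1+2\lambda-3>0$. Hence $Q_D\geq0$, and $Q_D(u)=0$ forces $\phi=0$. In that case $Q_D(u)\ge\int\psi_f^2$, so $\psi=0$ as well.
\end{proof}

For three bodies the action is a sum of three Kepler actions. We use this decomposition as in Venturelli's characterization of the Lagrange solutions \cite{Ven}.

\begin{proof}[Proof of Theorem \ref{teo-three}]
Let $s_0$ be an equilateral triangle with $|s_0|=1$. For $j=0,1,2$, let $z_j(q)$ be the $j$-th oriented side of $q$ divided, as a complex number, by the corresponding side of $s_0$. For a primitive cube root of unity $\xi$ we have
\begin{equation}\label{eq-sides}
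z_0+\xi z_1+\xi^2z_2=0 .
\end{equation}
Lagrange's identity for the moment of inertia gives
\[
|q|^2=\sum\kappa_j|z_j|^2,\qquad U(q)=U(s_0)\sum\frac{\kappa_j}{|z_j|},
\]
where $\kappa_j>0$ is proportional to the product of the two masses on that side and $\sum\kappa_j=1$. By Jensen's inequality, the minimal configurations are exactly the equilateral triangles. Differentiating twice, we obtain
\[
\langle Du,u\rangle=3\sum\kappa_j\big(\re z_j(u)\big)^2,\qquad Q_D(u)=\sum\kappa_jQ_{D_K}\big(z_j(u)\big).
\]

Observe that three real numbers satisfy \eqref{eq-sides} only if they are equal. Therefore, if $u\in F$ and the $z_j(u)$ have equal real parts, they also have equal imaginary parts, so that $u\in\CC s_0\cap F=\{0\}$. In particular, $D$ is positive definite.

By Lemma \ref{lem-arc}, $Q_D\ge0$. If $Q_D(u)=0$, each $z_j=z_j(u(f))$ minimizes $Q_{D_K}$, and thus
\[
(z_j)_{ff}+2i(z_j)_f=\frac{3\re z_j}{1+\cos f}.
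\]
The left-hand sides satisfy \eqref{eq-sides}, so the right-hand sides do too. The real parts of the $z_j$ are then equal for every $f$, and $u=0$. Hence $s_0$ is regular, and the first assertion of Theorem \ref{teo-N} applies.
\end{proof}

\subsection{Adding light bodies}\label{sec34}

It remains to prove the second assertion of Theorem \ref{teo-N}. Call a mass vector \emph{positive} if $D$ and $Q_D$ are positive definite at each of its minimal configurations.

If $D\ge0$ and $Q_D$ is positive definite, then $Q_D$ is coercive on $H^1_0$. Indeed, the term $\int\langle iu,u_f\rangle$ is weakly continuous, while the other terms are weakly lower semicontinuous and dominate $\int|u_f|^2$. By Hardy's inequality, coercivity survives small changes of $D$. Limits of minimal configurations, as the masses converge to positive values, are minimal. So the positive mass vectors form an open set, and we only have to find one for each $N$.

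The minimum points of $\mathcal F(q)=\frac12|q|^2+U(q)$ on $\CC^N$ are the points $\bar q=\mu^{1/3}s_0$, with $s_0$ minimal. The Hessian of $\mathcal F$ at $\bar q$, restricted to $F$, is $D$. Adding a body of mass $\varepsilon$ at $z\in\CC$ replaces $\mathcal F(q)$ by $\mathcal F(q)+\varepsilon\Phi_q(z)$, where
\[
\Phi_q(z)=\frac{|z|^2}2+\sum_j\frac{m_j}{|z-q_j|}.
\]
Let $d_1\ge d_2$ be the eigenvalues of $d^2\Phi_q(z)$, and let $\alpha_j$ be the angle between $z-q_j$ and an eigenvector for $d_1$. A direct computation gives
\begin{equation}\label{eq-trace}
d_1+2d_2-3=3\sum_j\frac{m_j\sin^2\alpha_j}{|z-q_j|^3},
\end{equation}
which is positive unless $z,q_1,\dots,q_N$ are collinear.

For $t>1$ let $\Psi(t)=\max\{(t-1)/3,\,3/(t-1)\}$, and define the finite sets
\[
\mathcal R_0=\{1\},\qquad\mathcal R_{l+1}=\mathcal R_l\cup\Psi^{-1}(\mathcal R_l).
\]
We say that a mass vector has property $(P_l)$ if it is positive and, for every minimum point $\bar q$ of $\mathcal F$ and every absolute minimum point $z$ of $\Phi_{\bar q}$, the points $z,\bar q_1,\dots,\bar q_N$ are not collinear, $d_2>0$, and $d_1/d_2\notin\mathcal R_l$.

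\begin{lemma}\label{lem-add}
If $(m_1,\dots,m_N)$ has property $(P_{l+1})$, then $(m_1,\dots,m_N,\varepsilon)$ has property $(P_l)$ for all sufficiently small $\varepsilon>0$.
\end{lemma}

\begin{proof}
It suffices to verify the conditions along a subsequence of any sequence $\varepsilon\to0$, with any choice of the minimum points. Let $(q^\varepsilon,z^\varepsilon)$ minimize $\mathcal F(q)+\varepsilon\Phi_q(z)$. Then $\mathcal F(q^\varepsilon)\le\min\mathcal F+O(\varepsilon)$, and $z^\varepsilon$ minimizes $\Phi_{q^\varepsilon}$. So we may assume $(q^\varepsilon,z^\varepsilon)\to(\bar q,z)$, where $\bar q$ minimizes $\mathcal F$ and $z$ minimizes $\Phi_{\bar q}$. In particular, $(q^\varepsilon,z^\varepsilon)$ is not collinear for small $\varepsilon$.

In the isometric coordinates $(q,\sqrt\varepsilon z)$, the Hessian converges to $d^2\mathcal F(\bar q)\oplus d^2\Phi_{\bar q}(z)$, since the mixed terms are $O(\sqrt\varepsilon)$. The new space $F$ converges to $F\oplus\CC$. Thus, after unitary identifications, the new operator $D$ converges to $D\oplus d^2\Phi_{\bar q}(z)$. This operator and its form $Q$ are positive definite, by the hypothesis, \eqref{eq-trace} and Lemma \ref{lem-arc}. So the new mass vector is positive for small $\varepsilon$.

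The new effective potential is $\Phi_{q^\varepsilon}+\varepsilon/|\cdot-z^\varepsilon|$. Let $\hat z^\varepsilon$ be one of its absolute minimum points. Along a subsequence, $\hat z^\varepsilon$ tends to an absolute minimum point $\hat z$ of $\Phi_{\bar q}$. If $\hat z\ne z$, the Hessians converge to $d^2\Phi_{\bar q}(\hat z)$, which is positive definite with ratio of eigenvalues outside $\mathcal R_l$.

If $\hat z=z$, then $Z^\varepsilon=\varepsilon^{-1/3}(\hat z^\varepsilon-z^\varepsilon)$ minimizes
\[
\varepsilon^{-2/3}\big(\Phi_{q^\varepsilon}(z^\varepsilon+\varepsilon^{1/3}Z)-\Phi_{q^\varepsilon}(z^\varepsilon)\big)+\frac1{|Z|}.
\]
The point $z^\varepsilon$ is a uniformly nondegenerate minimum of $\Phi_{q^\varepsilon}$. Comparison with a fixed value of $Z$ then shows that $|Z^\varepsilon|$ is bounded and bounded away from zero. In principal axes, a subsequence converges to a minimum point of
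\[
\tfrac12\big(d_1Z_1^2+d_2Z_2^2\big)+\frac1{|Z|},
\]
and the Hessians converge too. Since $d_1>d_2$, that point has $Z_1=0$ and $|Z|^{-3}=d_2$. The Hessian there is $\operatorname{diag}(d_1-d_2,\,3d_2)$. It is positive definite, and the ratio of its eigenvalues is $\Psi(d_1/d_2)\notin\mathcal R_l$. In both cases $(P_l)$ holds for small $\varepsilon$.
\end{proof}

\begin{proof}[Proof of the second assertion of Theorem \ref{teo-N}]
For two bodies $F=\{0\}$, so every mass vector is positive. With $M=m_1+m_2$, we have $|\bar q_1-\bar q_2|^3=M$ and
\[
\Phi_{\bar q}(z)=\sum_{j=1}^2m_j\Big(\frac{|z-\bar q_j|^2}{2M}+\frac1{|z-\bar q_j|}\Big)+\text{const}.
\]
The absolute minima are the two equilateral points, where
\[
d_1+d_2=3,\qquad d_1d_2=\frac{27m_1m_2}{4M^2}.
\]
Therefore $(m_1,m_2)$ has property $(P_{N-2})$ for all but finitely many ratios $m_2/m_1$. Applying Lemma \ref{lem-add} $N-2$ times gives a positive vector of $N$ masses. All nearby mass vectors are positive, and so all their minimal configurations are regular.
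\end{proof}

\end{document}
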